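\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title{Central extensions of contactomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the relations between commutators in the identity component $\Cont_0(M)$ of the group of compactly supported smooth contactomorphisms of a contact manifold $M$. We show that, in every dimension at least three, the universal central extension of this abstract group is its universal covering group. Its Schur multiplier is therefore its fundamental group. More generally, we prove the contact version of the Haefliger--Thurston conjecture in degree two. As a consequence, the second bounded cohomology of $\Cont_0(M)$ is the space of homogeneous quasi-morphisms on its universal covering group.
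\end{abstract}

\section{Introduction}

Let $M$ be a cooriented contact manifold without boundary, of dimension $m=2n+1\geq 3$. Denote by $\Cont_c(M)$ the group of compactly supported $C^\infty$ contactomorphisms of $M$, by $\Cont_0(M)$ its identity component and by $\widetilde{\Cont}_0(M)$ the universal covering group of the latter. We are interested in these groups as abstract groups. The homology of a group always means that of the discrete group, with integer coefficients.

The first question about such a group is whether its elements are products of commutators. For diffeomorphisms, this was answered by Thurston \cite{Th} and Mather \cite{Ma2}. The number of commutators needed, and the quasi-morphisms which bound it from below, were later studied by Burago, Ivanov and Polterovich \cite{BIP} and, for the annulus, by Militon \cite{Mi}. For contactomorphisms, perfectness was proved by Tsuboi in low regularity \cite{Ts2} and by Rybicki in class $C^\infty$ \cite{Ry}.

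The next question is to find the relations between these commutators, that is, the second homology group. A perfect group has a universal central extension, whose kernel is this homology group. The universal covering is an obvious central extension, and one asks whether there are others. In dimension one there are, because of the Godbillon--Vey class. We prove that there are none in higher dimensions.

\begin{theorem}\label{uce}
The group $\widetilde{\Cont}_0(M)$ is the universal central extension of the abstract group $\Cont_0(M)$. In particular,
$$H_2(\Cont_0(M))\cong\pi_1(\Cont_0(M)).$$
\end{theorem}

No continuity or measurability is assumed of the extensions. Theorem \ref{uce} comes from a vanishing theorem. For a topological group $G$, write $G^\delta$ for the underlying discrete group and $\Bbar G$ for the homotopy fibre of $BG^\delta\to BG$.

\begin{theorem}\label{main}
We have $H_1(\Bbar\Cont_0(M);\Z)=H_2(\Bbar\Cont_0(M);\Z)=0$. Hence the map
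$$H_k(B\Cont_c(M)^\delta;\Z)\longrightarrow H_k(B\Cont_c(M);\Z)$$
is bijective for $k\leq2$ and surjective for $k=3$.
\end{theorem}

Nariman \cite{Na} conjectured that this map is bijective for $k\le m$ and surjective for $k=m+1$. This is the contact version of a conjecture of Haefliger and Thurston, and it is motivated by Feigin's computations for formal contact vector fields. Degree one goes back to Rybicki's work, and our argument includes a short new proof of it. Degree two was, to our knowledge, open for every contact manifold.

Here is a consequence for quasi-morphisms.

\begin{theorem}\label{qm}
The space $H^2_b(\Cont_0(M);\R)$ is isomorphic to the space of homogeneous quasi-morphisms on $\widetilde{\Cont}_0(M)$.
\end{theorem}

\underline{Remark}: we prove nothing about Nariman's conjecture beyond the range of Theorem \ref{main}. Section \ref{thin} uses in an essential way that the cycles have dimension two.

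\medskip

The proof has two parts. First, a Newton scheme replaces a $2$-cycle by homologous cycles which tend to the identity very fast, while their number of simplices grows slowly. The cycle then bounds an infinite chain. Second, we convert this infinite chain into a finite one, by placing all its simplices side by side in $\R^m$.

Several ideas come from earlier work. Infinite repetition is Mather's trick \cite{Ma1}. Infinite constructions were applied to special $2$-cycles of circle diffeomorphisms by Tsuboi \cite{Ts1}, and to rapidly convergent sequences of diffeomorphisms by Avila \cite{Av} and Militon \cite{Mi2}. The iteration is of Nash--Moser type \cite{Ha}, and its use of commutators recalls the Solovay--Kitaev algorithm \cite{Ki}. Skryabin \cite{Sk} computed low degree cohomology of Lie algebras of vector fields by purely algebraic means, and Section \ref{lie} is in the same spirit.

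In the next section, we state two propositions, one for each part of the proof, and we deduce Theorem \ref{main} for $M=\R^m$. The third section contains estimates on commutators close to the identity. The two propositions are proved in the fourth and fifth sections. In the last section, we pass to other contact manifolds and prove the three theorems. Elementary estimates are collected in an appendix.

\section{Cycles close to the identity}

We write $[f,g]=fgf^{-1}g^{-1}$ and ${}^hf=hfh^{-1}$. We use the unnormalized bar complex $C_*(\cdot)$, so that $\partial[f|g]=[g]-[fg]+[f]$. The \emph{edges} of a simplex $[g_1|\dots|g_d]$ are the products $g_i\cdots g_j$. The support of a chain is the union of the supports of its edges. The number of simplices of a chain $c$, counted with multiplicity, is denoted by $|c|$.

\subsection{Small cycles}

Let $G=\Cont_0(M)$. For a compact set $K$, let $G_K$ be the group of contactomorphisms supported in $K$, with the $C^\infty$ topology. Paths and singular simplices in $G$ are always supported in a compact set. The space $\Bbar G$ is the realization of the quotient of the singular complex of $G$ by left translations, and $\pi_1(\Bbar G)=\widetilde{\Cont}_0(M)$.

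Recall that the graph of a contactomorphism close to the identity defines a Legendrian submanifold, which is the $1$-jet of a function. This gives a chart from a neighbourhood of the identity in $G_K$ to a neighbourhood of $0$ in the space of functions supported in $K$ (see \cite{Ba,Ry}). Cutting off this function yields the \emph{fragmentation lemma}: if $K$ is covered by open sets $V$ and $W$, every $f\in G_K$ close to the identity can be written $f_1f_2$, where $f_1$ and $f_2$ are supported in fixed compact subsets of $V$ and $W$ and tend to the identity with $f$.

We say that an element is \emph{small} if it lies in a suitable neighbourhood of the identity in $G_K$, which we allow ourselves to shrink finitely many times. A chain is small if its edges are. By coning in the chart and by induction on $d\le3$, small simplices $[g_1|\dots|g_d]$ are realized by singular simplices with vertices $\id,g_1,g_1g_2,\dots$, compatibly with faces. Two such realizations are homotopic. This gives the following standard facts, and their analogues in degree one.

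\begin{enumerate}
\item[(S1)] A small $2$-cycle $z$ has a class $\cl z\in H_2(\Bbar G)$. This class is additive, and it vanishes on boundaries of small $3$-chains.
\item[(S2)] For a singular cycle supported in $K$, subdivision gives representatives of its class of the form $\cl z$, with $z$ arbitrarily close to the identity in $G_K$.
\item[(S3)] If $(h_t)$ is a path in $G_K$ starting at the identity and all the cycles ${}^{h_t}z$ are small, then $\cl{{}^{h_1}z}=\cl z$.
\end{enumerate}

For (S3), subdivide the path and use the usual prism, which is a small chain when the conjugating element is small. Note also that conjugation by an element of $G$ acts trivially on $H_*(\Bbar G)$, as $G$ is connected.

\subsection{The standard contact space}

Until the end of Section \ref{sum}, $M=\R^m$ with coordinates $(x,y,t)$ and contact form $\alpha=dt+\sum(x_idy_i-y_idx_i)$. This form is left invariant for the Heisenberg product
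$$(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'-x\cdot y'+y\cdot x').$$
The dilations $D_\lambda(x,y,t)=(\lambda x,\lambda y,\lambda^2t)$ and the vertical translations $V_h(x,y,t)=(x,y,t+h)$ are contactomorphisms. On any compact set, they coincide with elements of $G$. Let
$$B(R)=\{|x|\le R,\ |y|\le R,\ |t|\le R^2\}.$$

We write $\|\cdot\|_s$ for the $C^s$ norm of a function or a vector field. For a diffeomorphism, $\|f\|_s$ means $\|f-\id\|_s$. For a chain, it means the maximum over the edges.

A function $H$ determines the contact vector field $X_H$ such that $\alpha(X_H)=H$. With $A_i=\partial_{x_i}+y_i\partial_t$ and $B_i=\partial_{y_i}-x_i\partial_t$,
$$X_H=H\partial_t+\frac12\sum_i\big((A_iH)B_i-(B_iH)A_i\big),\qquad \mathrm{div}X_H=(n+1)\partial_tH.$$
The bracket of contact vector fields corresponds to
\begin{equation}\label{bracket}
\{F,H\}=X_FH-(\partial_tF)H=\mathrm{div}(HX_F)-(n+2)(\partial_tF)H.
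\end{equation}
For $H$ with compact support, let $e(H)\in G$ be the time-one map of $-X_H$.

For a point $p$, let $\ell_p(v)$ be the last coordinate of $p^{-1}v$. This affine function of $v$ satisfies
$$\ell_p(p)=0,\qquad d\ell_p=\alpha_p,\qquad X_{\ell_p}(p)=0,\qquad \partial_t\ell_p=1.$$
Denote by $P_0,\dots,P_m$ the functions $1,x_i,y_i,t$, and write $\ell_p=-(n+2)\sum_jL_j(p)P_j$, with $L_j$ affine. Then (\ref{bracket}) gives, for every $H$,
\begin{equation}\label{perfect}
H=\sum_{j=0}^m\{P_j,L_jH\}.
\end{equation}
Here $P_j$ may be replaced by $\chi P_j$, where $\chi$ is equal to $1$ near the support of $H$.

\subsection{Two propositions}

\begin{proposition}\label{reduce}
There are constants $S,\kappa,R,\varepsilon,C$ and $(C_s)$ with the following property. Let $\tau<\varepsilon$ and let $z$ be a $2$-cycle supported in $B(2)$ with $\|z\|_S\le\tau^5$. Then there are a $2$-cycle $z'$ and a $3$-chain $w$, supported in $B(R)$, such that $z-z'=\partial w$, the numbers $|z'|$ and $|w|$ are at most $C|z|\log(1/\tau)$, and, for all $s$,
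\begin{equation}\label{step}
\begin{gathered}
\|z'\|_0\le C\tau^6,\qquad\|w\|_0\le C\tau,\\
\|z'\|_s,\ \|w\|_s\le C_s\tau^{-\kappa}(1+\|z\|_s).
\end{gathered}
\end{equation}
\end{proposition}

A sequence of non-negative numbers is \emph{moderate} if it is $O(\exp(k^c))$ for some $c$, and \emph{negligible} if it is $O(\exp(-k^c))$ for every $c$. A sequence of finite subsets of $G$ is \emph{negligible} if it is supported in boxes $B(R_k)$ with $(R_k)$ moderate and if, for each $s$, the maximum of the $C^s$ norms is negligible. For chains, this refers to the sets of edges. This property is preserved by conjugation by $D_{\lambda_k}$ when $\lambda_k$ and $1/\lambda_k$ are moderate.

\begin{proposition}\label{summation}
Let $(z_k)$ and $(w_k)$ be negligible sequences of $2$-cycles and $3$-chains, with $|z_k|$ and $|w_k|$ moderate and $\partial w_k=z_k-z_{k+1}$. Suppose that $z_k$ is supported in $B(R_k)$, with $R_k\geq1$ moderate. Then, for $k$ large, the conjugate of $z_k$ by $D_{1/R_k}$ has zero class in $H_2(\Bbar G)$.
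\end{proposition}

The following lemma will be used twice. Its objects are diffeomorphisms or finite sets of diffeomorphisms, supported in a fixed compact set.

\begin{lemma}\label{iteration}
Suppose that, for $\tau<\varepsilon$, a rule associates to each object $z$ with $\|z\|_S\le\tau^5$ two objects $z'$ and $w$ which satisfy (\ref{step}). There are $S_0$ and $\varepsilon_0$ such that, if $\tau_0<\varepsilon_0$ and $\|z_0\|_{S_0}\le\tau_0^5$, the rule can be iterated indefinitely with $\tau_{k+1}=\tau_k^{11/10}$ and $z_{k+1}=z_k'$. Moreover, for each $s$ there are $S(s)$ and $C_s'$, independent of $\tau_0$ and $z_0$, such that
$$\|z_k\|_s,\ \|w_k\|_s\le C'_s\,\tau_k^{1/2}\,(1+\|z_0\|_{S(s)}).$$
\end{lemma}

\begin{proof}
We may assume $\tau_0\le1/2$. We have $\tau_0\cdots\tau_{k-1}\geq\tau_k^{10}$, and any geometric sequence is $O(1/\tau_k)$. Thus, as long as the iteration is defined,
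$$\|z_k\|_s,\ \|w_k\|_s\le C_s''\,\tau_k^{-11\kappa-1}(1+\|z_0\|_s).$$
The exponent does not depend on $s$. For $k\geq 1$, we also have $\|z_k\|_0\le C\tau_k^{60/11}$, and $60/11>5$. Interpolating between the $C^0$ norm and the $C^{S_0}$ norm, with $S_0$ large and then $\varepsilon_0$ small, we get $\|z_k\|_S\le\tau_k^5$. So the iteration continues. The last assertion follows by the same interpolation.
\end{proof}

\begin{proof}[Proof that $H_2(\Bbar G)=0$ for $M=\R^m$]
Take a class in $H_2(\Bbar G)$. After conjugation, it is represented by a singular cycle supported in $B(2)$. By (S2), it is equal to $\cl{z_0}$, with $z_0$ supported in $B(2)$ and as close to the identity as we wish.

We may assume $R\ge2$. Apply Lemma \ref{iteration} to the rule given by Proposition \ref{reduce}, followed by the conjugation of $z'$ by $D=D_{2/R}$. If $\tau_0$ and $z_0$ are well chosen, all the chains obtained are small. Hence $\cl{z_k}=\cl{z_0}$ for all $k$, by (S1) and (S3).

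The sequence $(\tau_k)$ is negligible, and $|z_k|$ and $|w_k|$ are $\exp(O(k^2))$. The conjugates of $z_k$ and $w_k$ by $D^{-k}$ therefore satisfy the hypotheses of Proposition \ref{summation}. By this proposition and (S3), $\cl{z_k}=0$ for $k$ large.
\end{proof}

\section{Commutators close to the identity}

\subsection{Families}\label{families}

In order to replace estimates by algebra, we treat all small simplices at once. For $d=1$ or $2$, let $\Omega_d(S,\varepsilon)$ be the set of pairs $(\tau,\sigma)$, where $0<\tau<\varepsilon$ and $\sigma$ is a $d$-simplex supported in $B(2)$ with $\|\sigma\|_S\le\tau^5$.

A \emph{family} is a map defined on one of these sets, whose values are functions or contactomorphisms supported in a fixed compact set. No regularity in $(\tau,\sigma)$ is required. Two families are identified if they agree on some $\Omega_d(S,\varepsilon)$.

\begin{itemize}
\item A family $u$ has \emph{order} $a$ if, for each $s$, we have $\|u\|_s=O(\tau^a)$ on some set $\Omega_d(S,\varepsilon)$, which may depend on $s$.
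\item A family $u$ is \emph{tame} if there are a number $\kappa$ and one set $\Omega_d(S,\varepsilon)$ on which $\|u\|_s\le C_s\tau^{-\kappa}(1+\|\sigma\|_s)$ for all $s$.
\end{itemize}

For an integer $a\ge1$, let $\Gamma_a$ be the set of tame families of contactomorphisms of order $a$. The edges of $\sigma$ are elements of $\Gamma_5$. Let $\X$ be the space of families of functions of order $0$ which are tame together with each of their partial derivatives. It is a Lie algebra. It is stable under differentiation and under multiplication by a fixed smooth function. It is also stable under the integrations which occur in the Poincar\'e lemma with compact supports.

\begin{lemma}\label{graded}
The $\Gamma_a$ are groups and $[\Gamma_a,\Gamma_b]\subset\Gamma_{a+b}$. The map $H\mapsto e(\tau^aH)$ induces an isomorphism $\X/\tau\X\to\Gamma_a/\Gamma_{a+1}$, and
$$[e(\tau^aF),e(\tau^bH)]\equiv e(\tau^{a+b}\{F,H\})\mod\Gamma_{a+b+1}.$$
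\end{lemma}

\begin{proof}
By Lemma \ref{products}, products and inverses of elements of $\Gamma_1$ are tame, and so is $e(\tau^aH)$. The statements on orders and the last formula follow from Lemma \ref{taylor}. This lemma also shows that our map is a homomorphism, whose kernel consists of the $H\in\X$ of order $1$. These form $\tau\X$.

To prove surjectivity, take $u\in\Gamma_a$ and put $H_0=-\tau^{-a}\alpha(u-\id)$. This family is tame and has order $0$. Let $H$ be its convolution with a mollifier at scale $\tau$. A derivative of $H$ of order $j$ has $C^s$ norm $O(\tau^{-j}\|H_0\|_s)$, so that $H\in\X$. Moreover $H-H_0$ has order $1$. By Lemma \ref{chart}, $u-\id+\tau^aX_H$ has order $a+1$. Hence $u\equiv e(\tau^aH)$ modulo $\Gamma_{a+1}$.
\end{proof}

Together with (\ref{perfect}), this shows that every $u\in\Gamma_a$, with $a\geq2$, can be written
\begin{equation}\label{approx}
u=\prod_{j=0}^m\big[e(\tau\chi P_j),\,e(\tau^{a-1}L_jH)\big]\cdot u',\qquad u'\in\Gamma_{a+1}.
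\end{equation}
The supports of $H$ and of $u'$ lie at distance $O(\tau)$ from the support of $u$.

\subsection{Exact factorizations}

The map $V_{100}D_{1/2}V_{-100}$ is the time-one map of a contact flow which sends $B(20)$ into itself. Cutting off this flow, we get an element $T\in G$, supported in $B(21)$, which is the time-one map of a flow and which coincides with this map on $B(20)$. The boxes $T^k(B(3))$, $k\geq0$, are pairwise disjoint. For contactomorphisms $f_k$ supported in $B(3)$, put
$$\bigoplus_kf_k=\prod_k{}^{T^k}\!f_k.$$
The $C^s$ norm of the $k$-th factor is $O(4^{ks}\|f_k\|_s)$. The product is therefore smooth as soon as $4^{ks}\|f_k\|_s\to0$ for every $s$. The operation $\bigoplus$ is a homomorphism.

\begin{proposition}\label{factor}
Let $\ell=m+3$. There are $S_0$ and $\varepsilon_0$ such that, if $\tau<\varepsilon_0$, every $f\in G$ supported in $B(1)$ with $\|f\|_{S_0}\le\tau^5$ can be written $\prod_{i=1}^\ell[a_i,b_i]$, with the following properties. The factors $a_i,b_i$ are supported in $B(21)$. For each $s$, their $C^s$ norms are at most $C_s\tau^{1/4}$ provided that $\|f\|_{S(s)}\le1$, where $S(s)$ and $C_s$ depend only on $s$.
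\end{proposition}

\begin{proof}
Apply (\ref{approx}) with $d=1$ and $a=5$ to the tautological family $(\tau,[f])\mapsto f$, taking $\chi$ supported in $B(3)$. We get a rule $f\mapsto f'$ which satisfies (\ref{step}), where $w$ is the set of the $2m+2$ factors of the commutators. Iterate it by Lemma \ref{iteration}, starting with $f_0=f$ and $\tau_0=\tau$. The supports grow by $O(\tau_k)$ at each step, so they stay in $B(2)$. We obtain
$$f_k=\prod_{j=0}^m[a_{jk},b_{jk}]\cdot f_{k+1}.$$
Put $F=\bigoplus_k f_k$, $F'=\bigoplus_k f_{k+1}$, $a_j=\bigoplus_ka_{jk}$ and $b_j=\bigoplus_kb_{jk}$. These maps are smooth, and their $C^s$ norms are $O(\tau^{1/2})$ when $\|f\|_{S(s)}\le1$. We have $F=\prod_j[a_j,b_j]\cdot F'$ and $F=f\cdot{}^TF'$. Hence
$$f=\prod_{j=0}^m[a_j,b_j]\cdot[F',T].$$

It remains to get rid of $T$, which is not small. Let $N=\lceil\tau^{-1/4}\rceil$, let $U$ be the time $1/N$ map of the flow of $T$, and put
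$$W={}^{U^{N-1}}\!F'\cdots{}^{U}\!F'\cdot F'.$$
Then ${}^UW={}^TF'\cdot W\cdot F'^{-1}$, which gives $[F',T]=[F',W]\,[W,U]$. By Lemmas \ref{products} and \ref{taylor}, after increasing $S_0$ if necessary, the $C^s$ norms of $U$ and $W$ are $O(\tau^{1/4})$.
\end{proof}

\begin{corollary}\label{negl}
Let $(\mathcal S_k)$ be a negligible sequence of finite subsets of $G$. After discarding finitely many terms, one can choose for each $f\in\bigcup\mathcal S_k$ one factorization as a product of $\ell$ commutators, in such a way that the sets of factors of the elements of $\mathcal S_k$ form a negligible sequence.
\end{corollary}

\begin{proof}
Let $\mathcal S_k$ be supported in $B(R_k)$, with $R_k\ge1$ moderate and increasing. Choose a decreasing negligible sequence $\tau_k>0$ such that $R_k^{2S_0}\|f\|_{S_0}\le\tau_k^5$ for $f\in\mathcal S_k$. For the identity, take trivial factors. Any other $f$ belongs to finitely many $\mathcal S_k$. Let $k_1$ and $k_2$ be the first and the last such indices. Apply Proposition \ref{factor}, with $\tau=\tau_{k_2}$, to the conjugate of $f$ by $D_{1/R_{k_1}}$, and conjugate back. If $f\in\mathcal S_k$, its factors are supported in $B(21R_k)$. For each $s$ and for $k$ large, their $C^s$ norms are at most $C_sR_k^2\tau_k^{1/4}$.
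\end{proof}

\section{Reduction of the size of a cycle}

We now prove Proposition \ref{reduce}. We start with its infinitesimal version.

\subsection{Cocycles on the Lie algebra}\label{lie}

Let $A$ be an abelian group. The maps considered here are only assumed to be additive in each variable. As $\X$ is a $\Q$-vector space, such a map vanishes as soon as a non-zero multiple of it vanishes.

\begin{lemma}\label{noform}
Let $b:\X\times\X\to A$ be biadditive. Suppose that
$$b(\{P,F\},H)+b(F,\{P,H\})=0$$
for every rational polynomial $P$ of degree at most $3$. Then $b=0$.
\end{lemma}

\begin{proof}
View $b$ as a map on $\X\otimes_\Z\X$. Call $p$ and $q$ the variables of the two factors. Rational polynomials in $(p,q)$ and partial derivatives act on this tensor product. By (\ref{bracket}), the hypothesis says that $b\circ\mathcal L_P=0$, where
$$\mathcal L_P=\sum_l\partial_{p_l}\circ X_P^l(p)+\sum_l\partial_{q_l}\circ X_P^l(q)-(n+2)\big(\partial_tP(p)+\partial_tP(q)\big).$$
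We may compose on the right with a polynomial in $(p,q)$ and take sums. Therefore $b\circ\mathcal L_P=0$ remains true when the coefficients of $P$ are polynomials in $(p,q)$, which are treated as parameters in the computation of $X_P$ and $\partial_tP$.

Let $u_1,\dots,u_m$ be the coordinates of $q^{-1}p$. First take
$$P(v)=\ell_p(v)\,(q^{-1}v)_i\,(q^{-1}v)_j.$$
It vanishes to second order at $q$. At $p$, it satisfies $X_P=0$ and $\partial_tP=u_iu_j$. Thus $b\circ u_iu_j=0$.

Next take $P=2\ell_q$. Then $X_P$ is the generator $Y$ of the dilations centred at $q$. It vanishes at $q$, its divergence is $2n+2$, and $\partial_tP=2$. Hence
$$\mathcal L_P=\sum_lY^l(p)\,\partial_{p_l}-(2n+6),$$
where the $Y^l(p)$ lie in the ideal generated by the $u_i$. We have $Yu_j=d_ju_j$ with $d_j\in\{1,2\}$. Therefore
$$0=b\circ\mathcal L_P\circ u_j=(d_j-2n-6)\,b\circ u_j.$$
So $b\circ u_j=0$ for all $j$. Finally, $0=b\circ\mathcal L_P=-(2n+6)\,b$.
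\end{proof}

\begin{proposition}\label{algebra}
Let $r\geq5$ and let $\omega_i:\X\times\X\to A$, $1\le i\le r-1$, be biadditive maps. Suppose that $\omega_i(F,H)=-\omega_{r-i}(H,F)$ and that
\begin{equation}\label{jacobi}
\omega_{i+j}(\{P,F\},H)+\omega_i(F,\{P,H\})=\omega_j(P,\{F,H\})
\end{equation}
for all $P,F,H\in\X$ and $i,j\ge1$ with $i+j<r$. Then there is an additive map $\lambda:\X\to A$ such that $\omega_i(F,H)=\lambda(\{F,H\})$ for all $i$.
\end{proposition}

\begin{proof}
\emph{Locality.} Suppose that $F$ and $H$ are supported in disjoint compact sets. We claim that $\omega_i(F,H)=0$. By antisymmetry, we may assume $i\geq2$. By (\ref{perfect}), $F$ is a sum of brackets of elements supported away from $H$, and the claim follows from (\ref{jacobi}). Using cut-off functions, we can thus define $\omega_i(P,H)$ for a polynomial $P$ and $H\in\X$. Identity (\ref{jacobi}) remains valid when $P$, or both $P$ and $F$, are polynomials.

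\emph{The $\omega_i$ are equal.} Put $\Delta_i=\omega_{i+1}-\omega_i$. Subtracting (\ref{jacobi}) for the indices $(i,2)$ from (\ref{jacobi}) for the indices $(i+1,1)$ gives
$$\Delta_i(F,\{P,H\})=-\Delta_1(P,\{F,H\}),\qquad1\le i\le r-3.$$
Brackets span $\X$, so $\Delta_1=\dots=\Delta_{r-3}$. Call this map $\Delta$. By antisymmetry, $\Delta_i(F,H)=\Delta_{r-1-i}(H,F)$. Taking $i=2$, which is at most $r-3$, we see that $\Delta$ is symmetric. Taking $i=1$, we see that $\Delta_{r-2}=\Delta$. Now
$$\Delta(\{P,F\},H)=\Delta(H,\{P,F\})=-\Delta(P,\{H,F\})=-\Delta(F,\{P,H\}).$$
By Lemma \ref{noform}, $\Delta=0$. We write $\omega$ for the common value of the $\omega_i$, and $\varphi_P=\omega(P,\cdot)$. For polynomials $P$ and $P'$, identity (\ref{jacobi}) reads
\begin{equation}\label{cocycle}
\varphi_{\{P,P'\}}(H)=\varphi_P(\{P',H\})-\varphi_{P'}(\{P,H\}).
\end{equation}

\emph{Construction of $\lambda$.} Let $\mathfrak h$ be the rational span of $1,x_i,y_i$. For $P\in\mathfrak h$, we have $\{P,H\}=X_PH$. The vector fields associated to this basis of $\mathfrak h$ are divergence free and form a frame. Let $\mu$ be the standard volume form. The maps
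$$P\otimes H\mapsto\iota_{X_P}(H\mu),\qquad (P\wedge P')\otimes H\mapsto\iota_{X_P}\iota_{X_{P'}}(H\mu)$$
identify the complex $\Lambda^2\mathfrak h\otimes\X\to\mathfrak h\otimes\X\to\X$ of Lie algebra chains with the last three terms of the de Rham complex with coefficients in $\X$. By the Poincar\'e lemma with compact supports, this complex is exact in the middle, and $\{\mathfrak h,\X\}$ is the space $\X_0$ of elements with zero integral. By (\ref{cocycle}), there is thus an additive map $\lambda$ on $\X_0$ such that $\lambda(\{P,H\})=\varphi_P(H)$ for $P\in\mathfrak h$.

Let $E=2t$, so that $X_E$ generates the dilations. It normalizes $\mathfrak h$, and
\begin{equation}\label{euler}
\{E,H\}\equiv-(2n+4)H\mod\X_0.
\end{equation}
For $P\in\mathfrak h$, identity (\ref{cocycle}) gives
$$\varphi_E(\{P,H\})=\lambda\big(\{\{E,P\},H\}+\{P,\{E,H\}\}\big)=\lambda(\{E,\{P,H\}\}).$$
So $\varphi_E=\lambda(\{E,\cdot\})$ on $\X_0$. By (\ref{euler}), $\lambda$ has a unique extension to $\X$ for which this equality holds everywhere. Subtracting $\lambda(\{\cdot,\cdot\})$ from $\omega$, we may assume that $\varphi_P=0$ for $P\in\mathfrak h$ and for $P=E$. We must show that $\omega=0$.

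\emph{Conclusion.} Give weight $1$ to $x_i$ and $y_i$, and weight $2$ to $t$. We show by induction on $d\le6$ that $\varphi_P=0$ for every rational polynomial $P$ which is homogeneous of weight $d$. For $P'\in\mathfrak h$, the polynomial $\{P',P\}$ has lower weight. By (\ref{cocycle}), $\varphi_P$ vanishes on $\X_0$. As $\{E,P\}=(d-2)P$, formulas (\ref{cocycle}) and (\ref{euler}) give
$$(d-2)\varphi_P=(2n+4)\varphi_P.$$
Since $n\geq1$, we have $d<2n+6$, so $\varphi_P=0$. This covers all polynomials of degree at most $3$. By (\ref{jacobi}) and Lemma \ref{noform}, $\omega=0$.
\end{proof}

\underline{Remark}: for $n=0$, the equality $d=2n+6$ holds for $P=t^3$. This is where the Gelfand--Fuks cocycle, and with it the Godbillon--Vey class, would appear.

\subsection{First step: a universal identity}

For two elements $u,v$ of a group, put
$$\theta(u,v)=[u|v]-[{}^uv|u].$$
Let $Q$ be the quotient of $C_2(\Gamma_1)$ by the subgroup generated by $\partial C_3(\Gamma_1)$, by $C_2(\Gamma_6)$, and by the chains $\theta(u,v)$ with $u\in\Gamma_1$ and $v\in\Gamma_{12}$. Let $\mathcal E$ be the central extension of $\Gamma_1$ by $Q$ with product
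$$(c,u)(c',v)=(c+c'+[u|v],uv).$$
Write $\tilde u=(0,u)$. The map $u\mapsto\tilde u$ is a homomorphism on $\Gamma_6$. The conjugate of $\tilde v$ by $\tilde u$ is $(\theta(u,v),{}^uv)$. So $\tilde\Gamma_{12}$ is a normal subgroup of $\mathcal E$, which meets $Q$ trivially.

For $r\le24$, let $\mathcal E_r$ be the subgroup generated by $\tilde\Gamma_{24}$ and by the commutators $[\tilde u,\tilde v]$ with $u\in\Gamma_i$, $v\in\Gamma_j$ and $i+j\geq r$. It is normal and it projects into $\Gamma_r$.

\begin{lemma}\label{trivial}
We have $\mathcal E_5\cap Q=0$.
\end{lemma}

\begin{proof}
Let $5\le r<24$. As $[\mathcal E,\mathcal E_r]\subset\mathcal E_{r+1}$, the group $A=\mathcal E_r/\mathcal E_{r+1}$ is central in $\mathcal E/\mathcal E_{r+1}$. Commutators therefore induce biadditive maps
$$\Gamma_i/\Gamma_{i+1}\times\Gamma_{r-i}/\Gamma_{r-i+1}\to A,$$
whose images generate $A$. By Lemma \ref{graded}, we can view them as maps $\omega_i:\X\times\X\to A$. They are antisymmetric, and (\ref{jacobi}) is the Hall--Witt identity. Let $\lambda$ be given by Proposition \ref{algebra}.

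The map $\lambda$ is onto $A$. It vanishes on $\tau\X$, because (\ref{perfect}) gives
$$\lambda(\tau H)=\sum_j\omega_1(\tau\chi P_j,L_jH)=0.$$
By Lemma \ref{graded}, the composition of $\lambda$ with the projection $A\to\Gamma_r/\Gamma_{r+1}$ sends a bracket $H$ to the class of $e(\tau^rH)$. The same holds for all $H$ by additivity, so the kernel of this composition is $\tau\X$. Hence the projection is injective, and $\mathcal E_r\cap Q\subset\mathcal E_{r+1}$.

It follows that $\mathcal E_5\cap Q\subset\mathcal E_{24}$. If $i+j\geq24$, one of $i$ and $j$ is at least $12$. Since $\tilde\Gamma_{12}$ is normal, $\mathcal E_{24}\subset\tilde\Gamma_{12}$, which meets $Q$ trivially.
\end{proof}

First take $d=1$. Using (\ref{approx}) repeatedly, write the tautological family $f$ as a product of commutators, each with total order at least $5$, times an element of $\Gamma_{24}$. Lifting this product gives an element $(\beta,f)$ of $\mathcal E_5$. Represent $\beta$ by a $2$-chain of families. Its value at $(\tau,[f])$ is a $2$-chain $\beta_\tau(f)$ of $G$, which depends only on $\tau$ and $f$.

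Now take $d=2$ and $\sigma=[f|g]$. We can pull back families by each of the three edges $f$, $g$ and $fg$, and this preserves orders and tameness. We get three elements of $\mathcal E_5$, and
$$(\beta(f),f)\,(\beta(g),g)\,(\beta(fg),fg)^{-1}\in\mathcal E_5\cap Q=0.$$
In other words, on some set $\Omega_2(S,\varepsilon)$,
\begin{equation}\label{universal}
[f|g]+\beta_\tau(f)+\beta_\tau(g)-\beta_\tau(fg)=\partial w+z'+\sum_i\pm\theta(u_i,v_i).
\end{equation}
Here $w\in C_3(\Gamma_1)$, $z'\in C_2(\Gamma_6)$, $u_i\in\Gamma_1$ and $v_i\in\Gamma_{12}$ are fixed, and they involve finitely many families.

\subsection{Second step: elimination of the chains $\theta(u,v)$}\label{thin}

\begin{lemma}\label{doubling}
Let $u\in\Gamma_1$ and $v\in\Gamma_{12}$. On some set $\Omega_2(S,\varepsilon)$, we can write $\theta(u,v)=\partial w+z'$, where the chains $w$ and $z'$ of $G$ are supported in a fixed compact set, have $O(\log(1/\tau))$ simplices, and satisfy (\ref{step}) with $\sigma$ in place of $z$.
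\end{lemma}

\begin{proof}
We use the congruences
\begin{align*}
\theta(aa',b)&\equiv\theta(a,{}^{a'}b)+\theta(a',b),\\
\theta(a,b')+\theta(a,b)&\equiv\theta(a,b'b)+[b'|b]-[{}^ab'|{}^ab].
\end{align*}
In each of them, the difference of the two sides is a $2$-cycle of a free group. It is therefore the boundary of a fixed $3$-chain, whose edges are fixed words in the letters involved.

By Lemma \ref{graded}, $u=e(\tau H_1)\cdots e(\tau^5H_5)\,u'$ with $u'\in\Gamma_6$. As $\theta(u',v)\in C_2(\Gamma_6)$, the first congruence reduces the lemma to the case $u=e(\tau^iH)$.

Choose $J$ with $\tau^{-6}\le2^J<2\tau^{-6}$. For $0\le j\le J$, put $u_j=e(2^{-j}\tau^iH)$, so that $u_{j-1}=u_j^2$. Define $v_0=v$ and $v_j={}^{u_j}v_{j-1}\cdot v_{j-1}$. The two congruences give
$$\theta(u_{j-1},v_{j-1})\equiv\theta(u_j,v_j)+[b'|b]-[{}^{u_j}b'|{}^{u_j}b],$$
with $b=v_{j-1}$ and $b'={}^{u_j}v_{j-1}$.

The element $v_j$ is a product of $2^j$ conjugates of $v$ by maps $e(s\tau^iH)$, $0\le s\le1$. These conjugates have $C^1$ norm $O(\tau^{12})$ and are uniformly tame. By Lemma \ref{products}, $\|v_j\|_1=O(\tau^6)$ and the $v_j$ are uniformly tame, the exponent $\kappa$ being increased by $6$. Thus the two triangles above may be put in $z'$. So may $\theta(u_J,v_J)$, since $\|u_J\|_0=O(\tau^6)$. The edges of the $3$-chains used are words of bounded length in the $u_j$ and the $v_j$, so they satisfy the estimates required of $w$. There are $J=O(\log(1/\tau))$ steps.
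\end{proof}

\begin{proof}[Proof of Proposition \ref{reduce}]
Apply (\ref{universal}) and Lemma \ref{doubling} to each triangle of $z$, with the same $\tau$, and add the results. The terms in $\beta_\tau$ add up to $\beta_\tau(\partial z)=0$. We obtain $z=\partial w+z'$ with the required estimates. The chain $z'$ is a cycle because $z$ is.
\end{proof}

\section{Summation of an infinite chain}\label{sum}

This section is devoted to the proof of Proposition \ref{summation}. All the infinite products below are taken over $k\geq k_0$. We make finitely many constructions, and in each of them the elements involved tend to the identity in $G_{B(21)}$ as $k_0\to\infty$. We take $k_0$ so large that they are all small.

\subsection{First step: turning triangles into cycles}

Call \emph{triangles of level $k$} the simplices of $z_k$ and of $z_{k+1}$ and the faces of the simplices of $w_k$. By Corollary \ref{negl}, write each of their edges as a product of $\ell$ commutators. Apply the corollary again to write each factor as a product of $\ell$ commutators. The factorizations depend only on the edge, and not on the triangle or on the level.

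In the free group on $a_1,b_1,\dots,a_\ell,b_\ell$, fix a $2$-chain $\gamma$ with boundary $[\prod[a_i,b_i]]$. Take three copies of these generators, with products of commutators $e_1,e_2,e_3$ and chains $\gamma_1,\gamma_2,\gamma_3$. Let $\Pi_0$ be the group defined by these generators and the relation $e_1e_2=e_3$. Then
$$\zeta=[e_1|e_2]-\gamma_1-\gamma_2+\gamma_3$$
is a $2$-cycle of $\Pi_0$. Let $\Pi$ be the finitely presented group obtained from $\Pi_0$ by adjoining new generators and by writing each old generator as a product of $\ell$ commutators of new ones.

Each triangle $\sigma$ now defines a homomorphism $\rho_\sigma:\Pi\to G$. The terms in $\gamma$ cancel along common edges, so that
\begin{equation}\label{closing}
\sum_\sigma n_\sigma\,(\rho_\sigma)_*\zeta=\sum_\sigma n_\sigma\,\sigma\qquad\text{whenever }\sum_\sigma n_\sigma\,\sigma\text{ is a cycle.}
\end{equation}

For a homomorphism $\rho:\Pi\to G$ with small generators, write $\cl\rho=\cl{\rho_*\zeta}$. If $\rho$ and $\rho'$ have commuting images, then
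\begin{equation}\label{add}
\cl{\rho\rho'}=\cl\rho+\cl{\rho'}.
\end{equation}
Indeed, the map $H_1(\Pi_0)\to H_1(\Pi)$ is zero. By the K\"unneth formula, the diagonal image of $\zeta$ in $\Pi\times\Pi$ is thus homologous to the sum of its images in the two factors. A fixed $3$-chain realizes this homology, and its image in $G$ is small.

\subsection{Second step: moving the cycles}

A translation $V_h$ is said to have \emph{size} $|h|$, and a dilation $D_\lambda$ size $|\log\lambda|$.

\begin{lemma}\label{transport}
For each $k$, consider finitely many homomorphisms $\rho_{ki}:\Pi\to G$ supported in compact sets $K_{ki}$, integers $J_{ki}\geq0$, and one vertical translation or dilation $g_k$ of size $O(\exp(-k^2))$. Suppose that, for each $k$, the sets $g_k^j(K_{ki})$, for all $i$ and $0\le j\le J_{ki}$, are pairwise disjoint and contained in $B(2)$. Suppose also that the generators of the corresponding conjugates of the $\rho_{ki}$ form a negligible sequence of sets. Then
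$$\Big\langle\bigoplus_k\prod_i\rho_{ki}\Big\rangle=\Big\langle\bigoplus_k\prod_i{}^{g_k^{J_{ki}}}\rho_{ki}\Big\rangle.$$
\end{lemma}

\begin{proof}
Cutting off a Hamiltonian, we get $\hat g_k\in G$ which is supported in $B(3)$, is equal to $g_k$ on $B(2)$, and has $C^s$ norm $O(\exp(-k^2))$ for each $s$. Then $g=\bigoplus\hat g_k$ is smooth and small. Let $\rho$ and $\rho'$ be the two homomorphisms of the statement, and put
$$\eta=\bigoplus_k\prod_i\ \prod_{0\le j<J_{ki}}{}^{g_k^j}\rho_{ki}.$$
The factors have disjoint supports, so $\eta$ is smooth and small, however large the $J_{ki}$ are. We have $\rho\cdot{}^g\eta=\eta\cdot\rho'$. Now use (\ref{add}) and (S3).
\end{proof}

By (S3), we are free to enlarge $R_k$. Choose an increasing moderate sequence $R_k$ of powers of $2$ such that $\rho_\sigma$ is supported in $B(R_k)$ for every triangle $\sigma$ of level $k$. Choose a moderate sequence of integers
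$$N_k\geq(R_{k+1}/R_k)^2\,(4|w_k|+|z_k|+|z_{k+1}|).$$
Let $\delta_k=\exp(-k^c)$, with $c\geq2$ so large that $r_k=3(N_k+1)R_k\delta_k$ is $O(\exp(-k^2))$. For integers $0\le a,b\le N_k$, put
$$\phi_k(a,b)=V_{(a(N_k+1)+b)h_k}\circ D_{\delta_k},\qquad h_k=3R_k^2\delta_k^2.$$
The images of $B(R_k)$ under these maps are pairwise disjoint and lie in $B(r_k)$.

A \emph{list} $Y$ consists, for each $k$, of at most $N_k$ triangles $\sigma_{ki}$ of level $k$, with repetitions allowed. A \emph{placement} assigns to them positions $(a_{ki},b_{ki})$, distinct for each $k$. It defines a homomorphism
$$\bigoplus_k\prod_i{}^{\phi_k(a_{ki},b_{ki})}\rho_{\sigma_{ki}},$$
which is smooth and small because $1/\delta_k$ is moderate.

\begin{lemma}\label{permute}
All the placements of the form $(a_{ki},0)$ or $(0,b_{ki})$ give the same class $\Sigma(Y)\in H_2(\Bbar G)$. If $Y$ is the disjoint union of two lists $Y'$ and $Y''$, then $\Sigma(Y)=\Sigma(Y')+\Sigma(Y'')$.
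\end{lemma}

\begin{proof}
Take any two placements $(a_{ki},0)$ and $(0,b_{ki})$. The translation $V_{h_k}$ moves the first one to $(a_{ki},b_{ki})$. The tracks are disjoint because the $a_{ki}$ are distinct. The translation $V_{(N_k+1)h_k}$ moves the second one to $(a_{ki},b_{ki})$. The tracks are disjoint because the $b_{ki}$ are distinct. Lemma \ref{transport} gives the first assertion, and the second follows from (\ref{add}).
\end{proof}

Let $z_k^+$ and $z_k^-$ be the positive and negative parts of $z_k$, and similarly for $w_k$. Denote by $Z^\pm$ the list whose term of level $k$ is $z_k^\pm$. Denote by $Z'^\pm$ the list whose term of level $k$ is $z_{k+1}^\pm$.

\begin{lemma}\label{relation}
We have $\Sigma(Z^+)-\Sigma(Z^-)=\Sigma(Z'^+)-\Sigma(Z'^-)$.
\end{lemma}

\begin{proof}
Let $W_j^\pm$ be the list of the $j$-th faces of the simplices of $w_k^\pm$. Put the $i$-th simplex of $w_k^+$, with the factorizations of its edges, in position $(i,0)$. Take the product over $i$ and apply $\bigoplus$. We get a single small $3$-simplex with factorized edges, whose faces are given by placements of the lists $W_j^+$. As in (\ref{closing}), the alternating sum of the four corresponding cycles is the boundary of this simplex. Hence $\sum_j(-1)^j\Sigma(W_j^+)=0$. The same holds for $W_j^-$.

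The equality $\partial w_k=z_k-z_{k+1}$ says that the two lists
\begin{gather*}
W_0^+\sqcup W_2^+\sqcup W_1^-\sqcup W_3^-\sqcup Z^-\sqcup Z'^+,\\
W_1^+\sqcup W_3^+\sqcup W_0^-\sqcup W_2^-\sqcup Z^+\sqcup Z'^-
\end{gather*}
coincide up to order at each level. We conclude by Lemma \ref{permute}.
\end{proof}

\subsection{Third step: shifting the levels}

Compute $\Sigma(Z^\pm)$ with the placement $(0,i)$, and $\Sigma(Z'^\pm)$ with the placement $(0,i(R_{k+1}/R_k)^2)$. With $q_k=\delta_{k+1}/\delta_k\le1/2$, we have
\begin{equation}\label{scale}
D_{q_k}\circ\phi_k\big(0,i(R_{k+1}/R_k)^2\big)=\phi_{k+1}(0,i).
\end{equation}

We claim that the class $\Sigma(Z'^\pm)$ does not change if we conjugate its term of level $k$ by $D_{q_k}$, for all $k$ at once. Regard this term as a single homomorphism supported in $B(r_k)$. Write $D_{q_k}=V_{-q_k^2}D_{q_k}V_1$, and apply Lemma \ref{transport} three times.
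\begin{itemize}
\item Write $V_1=(V_{1/J})^J$, with $3r_k^2\le1/J\le4r_k^2$. The successive images of $B(r_k)$ are disjoint.
\item Write $D_{q_k}=(D_\lambda)^{J'}$, with $3r_k^2\le1-\lambda^2\le4r_k^2$. This is possible for $k$ large. On $V_1(B(r_k))$ we have $|t-1|\le r_k^2$, and $\lambda^2(1+r_k^2)<1-r_k^2$. So the successive images of this box are disjoint.
\item Write $V_{-q_k^2}=(V_{-q_k^2/J})^J$. The box now has height $2q_k^2r_k^2$, and its successive images are again disjoint.
\end{itemize}
In each case the size of the step is $O(r_k^2)$. Each copy of a $\rho_\sigma$ is its conjugate by a translation and a dilation of ratio between $\delta_{k+1}$ and $1$, so these copies are negligible. This proves the claim.

Now conjugate by $T$, which does not change the class by (S3). By (\ref{scale}), we obtain exactly the placement of $Z^\pm$ with its term of level $k_0$ removed. By (\ref{add}) and Lemma \ref{relation}, the terms of level $k_0$ of $Z^+$ and of $Z^-$ have the same class.

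By (\ref{add}), the class of each of these two terms is the sum of the classes of its triangles. By (S3), we may replace each map $T^{k_0}\phi_{k_0}(0,i)$ by $D_{1/R_{k_0}}$. Finally, (\ref{closing}) shows that the difference of the two sums is the class of the conjugate of $z_{k_0}$ by $D_{1/R_{k_0}}$. This class is therefore zero for every large $k_0$, and Proposition \ref{summation} is proved.

\section{Generalization to other contact manifolds}

Let $M$ be as in the introduction. For an open set $O\subset M$, write $G(O)=\Cont_0(O)$. By Darboux's theorem, the fragmentation lemma and Proposition \ref{factor}, the following holds.

\begin{lemma}\label{local}
For each compact set $K\subset O$, there are an integer $N$ and a compact set $K'\subset O$ such that every $f\in G_K$ close to the identity is a product of $N$ commutators of elements of $G_{K'}$, which tend to the identity with $f$.
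\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{local}, every edge close enough to the identity bounds a small $2$-chain. Hence $H_1(\Bbar G(M))=0$.

Suppose that $O$ is contactomorphic to the interior of a box $B(r)$. A singular $2$-cycle supported in $O$ bounds in $\R^m$. After conjugation by a dilation, it bounds in $O$. On the support of the cycle, this dilation agrees with an element of $G(O)$. So $H_2(\Bbar G(O))=0$. Any cycle is supported in a finite union of such boxes. It therefore suffices to show that, if $H_2$ vanishes for two open sets $V$ and $W$, it vanishes for $O=V\cup W$.

Let $A=H_2(\Bbar G(O))$. Choose a singular cocycle with values in $A$ which induces the identity of $A$. Evaluating it on small triangles gives a function $c(f,g)$ which satisfies the cocycle identity for small elements. Define
$$(a,f)(b,g)=(a+b+c(f,g),fg),\qquad\tilde f=(0,f).$$
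Computations of bounded length with small elements can be made as in a central extension. In what follows, all the elements are small and are supported in fixed compact subsets of the open sets indicated.

For $f$ supported in $V$, write $f=\prod[a_i,b_i]$ in $V$ by Lemma \ref{local}, and put $s_V(f)=\prod[\tilde a_i,\tilde b_i]$. If such a product of commutators is trivial, the product of the lifted commutators is the class of a small $2$-cycle of $G(V)$, which is zero. So $s_V$ is well defined and multiplicative. By conjugating a factorization, we also see that
$$\tilde g\,s_V(f)\,\tilde g^{-1}=s_V({}^gf)$$
for small $g\in G(O)$. Define $s_W$ in the same way. By Lemma \ref{local} applied to $V\cap W$, the maps $s_V$ and $s_W$ agree on elements supported in $V\cap W$.

Fix a compact set $K\subset O$. For small $f\in G_K$, choose a fragmentation $f=f_1f_2$ and put $s(f)=s_V(f_1)s_W(f_2)$. Two fragmentations differ by an element supported in $V\cap W$, so $s$ is well defined. For $g=g_1g_2$,
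$$s(f)s(g)=s_V(f_1)\,s_V({}^{f_2}g_1)\,s_W(f_2)\,s_W(g_2)=s(fg).$$
Thus $c$ is a coboundary near the identity of $G_K$, and $\cl z=c(z)=0$ for every small cycle $z$ supported in $K$. By (S2), $A=0$.

The second assertion of the theorem follows from the Serre spectral sequence, since the homotopy fibre of $B\Cont_c(M)^\delta\to B\Cont_c(M)$ is $\Bbar\Cont_0(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uce}]
Let $\widetilde G=\widetilde{\Cont}_0(M)$. As $\widetilde G$ is the fundamental group of $\Bbar\Cont_0(M)$, the groups $H_1(\widetilde G)$ and $H_2(\widetilde G)$ are quotients of the homology groups of Theorem \ref{main}. So they vanish. A central extension with this property is universal, and its kernel is the second homology group of the quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qm}]
We have just seen that $H^1(\widetilde G;\R)=H^2(\widetilde G;\R)=0$. Hence $H^2_b(\widetilde G;\R)$ is the space of homogeneous quasi-morphisms on $\widetilde G$. Moreover, a surjection with abelian kernel induces an isomorphism on real bounded cohomology. For both facts, see \cite[Chapter 2]{Ca}.
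\end{proof}

\appendix
\section{Appendix: Estimates for diffeomorphisms close to the identity}

All the maps below are supported in a fixed compact subset of $\R^m$, and $s\geq1$. We use the interpolation inequality
$$\|Z\|_s\le C\|Z\|_0^{1-s/r}\|Z\|_r^{s/r}\qquad(s\le r),$$
and the usual estimates for composition and inversion (see \cite[Part II, Section 2]{Ha}): if $\|h\|_1\le1/2$, then
$$\|Z\circ h\|_s\le C_s\big(\|Z\|_s+\|Z\|_1\|h\|_s\big),\qquad\|h^{-1}\|_s\le C_s\|h\|_s.$$

\begin{lemma}\label{products}
If $\sum_i\|g_i\|_1\le1/4$, then $\|g_1\cdots g_N\|_s\le C_s\sum_i\|g_i\|_s$, where $C_s$ does not depend on $N$. If $\|X\|_1\le1/4$, the time-one map of the vector field $X$ satisfies $\|\exp X\|_s\le C_s\|X\|_s$.
\end{lemma}

\begin{proof}
We have $gh-\id=(h-\id)+(g-\id)\circ h$. For $s=1$, this shows that the partial products have norm at most $e^{1/4}-1<1/2$. For general $s$, it gives
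$$\|gh\|_s\le(1+C_s\|g\|_1)\|h\|_s+C_s\|g\|_s,$$
and the first assertion follows by induction. For the second, apply the first to $(\id+X/N)^N$ and let $N$ tend to infinity.
\end{proof}

\begin{lemma}\label{taylor}
Let $g=\id+X$ and $h=\id+Y$, with $a=\|X\|_{s+2}$ and $b=\|Y\|_{s+2}$ at most $1/8$. Then, in $C^s$ norm,
\begin{gather*}
gh-\id=X+Y+O(ab),\qquad\exp X-\id=X+O(a^2),\\
[g,h]-\id=DX\cdot Y-DY\cdot X+O(ab(a+b)).
\end{gather*}
Moreover, if $k$ and $k^{-1}$ range over a bounded set of $C^{s+1}$ diffeomorphisms and $\|g\|_s\le1$, then $\|{}^kg\|_s=O(\|g\|_s)$.
\end{lemma}

\begin{proof}
Apply Taylor's formula to the integral equation of the flow and to the identities
\begin{gather*}
gh-\id=Y+X\circ h,\qquad gh-hg=(X\circ h-X)-(Y\circ g-Y),\\
[g,h]-\id=(gh-hg)\circ(hg)^{-1},\qquad{}^kg-\id=(k\circ g-k)\circ k^{-1}.
\end{gather*}
\end{proof}

\begin{lemma}\label{chart}
Let $f=\id+Y$ be a contactomorphism and let $H=\alpha(Y)$. Then $\|Y-X_H\|_s\le C_s\|Y\|_{s+1}^2$.
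\end{lemma}

\begin{proof}
As $\alpha$ has affine coefficients, $f^*\alpha=\alpha+\mathcal L_Y\alpha+\nu$, where $\mathcal L_Y$ is the Lie derivative and $\nu=\sum(Y^{x_i}dY^{y_i}-Y^{y_i}dY^{x_i})$. The field $Z=Y-X_H$ is tangent to $\ker\alpha$. The forms $f^*\alpha$ and $\mathcal L_{X_H}\alpha$ vanish on $\ker\alpha$, so $\iota_Zd\alpha=-\nu$ on $\ker\alpha$. Since $d\alpha$ is non-degenerate there, $\|Z\|_s\le C_s\|\nu\|_s$.
\end{proof}

\end{document}
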